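\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cO}{\mathcal{O}}
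\newcommand{\TV}[1]{\left\Vert{#1}\right\Vert_{\mathrm{TV}}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\RW}{RW}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\SL}{SL}

\title{Exact Coupling of Random Walks with Singular Steps\\ on Simple Lie Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A random walk on a noncompact simple Lie group converges to a random flag, and two walks can be exactly coupled only if their limit flags have the same law. This paper asks when that condition is also sufficient for absolutely continuous initial laws. The step distribution $\mu$ is nondegenerate and has a finite first moment, but it may be singular. A necessary and sufficient criterion is given, and it is shown to hold for every $\mu$ that is not purely atomic. For finitely supported $\mu$ with algebraic entries there is a phase transition: the criterion holds when the entropy of the walk exceeds the sum of the positive Lyapunov exponents of the adjoint representation, and it fails when the entropy is smaller. As a consequence, Furstenberg's Poisson formula for bounded harmonic functions, classical for spread out $\mu$, is true in the first two cases and false in the third.
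\end{abstract}

\section{Introduction}

Let $G$ be a connected noncompact simple real Lie group with finite center, identity $e$ and Lie algebra $\fg$. The reader may think of $\SL_d(\R)$. Write $\|g\|$ for the operator norm of $\Ad g$. Throughout, $\mu$ is a Borel probability measure on $G$ with the following two properties. It is \emph{nondegenerate}, meaning that $\supp\mu$ generates a dense subsemigroup of $G$, and it has a \emph{finite first moment}, meaning that $\int\log\|g\|\,\mu(dg)<\infty$. Convolution powers are written $\mu^n$.

Let $X_1,X_2,\dots$ be independent with law $\mu$, and put $S_n:=X_1\dotsm X_n$. For $X_0$ independent of the steps and with law $\beta$, denote by $\RW(\beta,\mu)$ the law of the process $\{X_0S_n\}_{n\geq0}$. A \emph{successful exact coupling} of $\RW(\beta,\mu)$ and $\RW(\beta',\mu)$ is a realization of the two processes on one probability space in which they a.s.\ agree from some random time on. One exists if and only if
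\begin{equation}\label{eq:tv}
\TV{\beta*\mu^n-\beta'*\mu^n}\to0,\qquad n\to\infty,
\end{equation}
cf.\ \cite{Tho00}. Here $\TV{\cdot}$ is the total mass of the variation of a signed measure.

The classical theory of \eqref{eq:tv} assumes that $\mu$ is \emph{spread out}, that is, that some $\mu^n$ is not singular with respect to Haar measure. Thorisson \cite{Tho11} asked what happens on $\R$ for singular steps, and Murphy \cite{Mur} answered the question on all Abelian Polish groups. The obstructions there are arithmetic. On $\R$ they all disappear when $\beta$ and $\beta'$ are absolutely continuous, provided $\mu$ is not carried by a coset of a discrete subgroup \cite{Tho00}. The closing example of \cite{Mur}, on a free group, displays an obstruction of another kind: the walk has a limit at infinity, and the limit remembers the starting point.

On $G$ this limit is a flag. Let $P$ be a minimal parabolic subgroup and let $B:=G/P$ be the flag manifold. The walk $S_n$ converges to a random point $\xi\in B$, in a sense recalled in Theorem~\ref{thm:products}. If $\nu$ is the law of $\xi$, then the limit flag of $\RW(\beta,\mu)$ has law $\beta*\nu$. Walks that are successfully coupled have the same limit. The question is whether this is the only obstruction.

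\begin{definition}
The measure $\mu$ has the \emph{coupling property} if $\RW(\beta,\mu)$ and $\RW(\beta',\mu)$ admit a successful exact coupling for all absolutely continuous probability measures $\beta,\beta'$ on $G$ with $\beta*\nu=\beta'*\nu$.
\end{definition}

Absolute continuity serves only to remove the arithmetic obstructions. For instance, if $\mu$ is the simple random walk on a dense free subgroup, then $\delta_e$ and $\mu$ give the same limit law, but parity keeps the two walks apart.

The question is closely tied to an older one. Call $f\in L^\infty(G)$ \emph{harmonic} if $f(g)=\int f(gx)\,\mu(dx)$ for a.e.\ $g$. The \emph{Poisson formula} is said to hold for $\mu$ if every harmonic $f$ can be written as
\begin{equation}\label{eq:poisson}
f(g)=\int_B F(g\zeta)\,\nu(d\zeta)\quad\text{for a.e.\ }g,\qquad\text{with }F\in L^\infty(B).
\end{equation}
The following is due to Furstenberg for absolutely continuous $\mu$ and to Azencott in general. It needs no moment assumption.

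\begin{theorem}[\cite{Fur,Aze}]\label{thm:furstenberg}
If $\mu$ is spread out, then the Poisson formula holds.
\end{theorem}

For spread out measures the theory was later extended to general connected Lie groups; see \cite{Rau} and the survey \cite{Bab}. Much less is known for singular measures. Brofferio \cite{Bro} relates the boundary of a locally compact group to that of a countable dense subgroup and computes it for a group of affine maps. B\'enard and Frisch \cite{BF} classify the connected Lie groups on which no adapted measure has a nonconstant bounded harmonic function. Whether Theorem~\ref{thm:furstenberg} survives without the spread out assumption appears to have been open even for $\SL_2(\R)$.

Two numbers enter the answer. Let $\Lambda(\mu)$ be the sum of the positive Lyapunov exponents of $\Ad S_n$, counted with multiplicity. On $\SL_2(\R)$ this is twice the usual top exponent. For finitely supported $\mu$, let $h(\mu):=\lim H(\mu^n)/n$, where $H$ is Shannon entropy. The main results are collected in the next statement, whose parts are proved in separate sections.

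\begin{theorem}\label{thm:summary}
The following hold.
\begin{enumerate}
\item[(a)] If $\mu$ is not purely atomic, then it has the coupling property.
\item[(b)] Suppose $\mu$ is finitely supported and the matrices $\Ad g$, $g\in\supp\mu$, have algebraic entries in some basis of $\fg$. If $h(\mu)>\Lambda(\mu)$, then $\mu$ has the coupling property.
\item[(c)] If $\mu$ is finitely supported and $h(\mu)<\Lambda(\mu)$, then both the coupling property and the Poisson formula fail.
\item[(d)] If $\mu$ has the coupling property, then the Poisson formula holds, and for all absolutely continuous $\beta,\beta'$,
\[
\lim_{n\to\infty}\TV{\beta*\mu^n-\beta'*\mu^n}=\TV{\beta*\nu-\beta'*\nu}.
\]
\end{enumerate}
\end{theorem}

Part (a) asks nothing quantitative of the continuous part of $\mu$, which may be carried by a set of Hausdorff dimension zero. Among purely atomic measures, the critical case $h(\mu)=\Lambda(\mu)$ is not settled here. Neither are measures of infinite support, or measures with $h(\mu)>\Lambda(\mu)$ that lack the separation property of Section~\ref{sec:finite}.

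Several ideas are borrowed. Letting the walk magnify a tiny displacement, and then applying Lusin's theorem to gain invariance, is the exponential drift of Benoist and Quint \cite{BQ11}. Measuring the displacement modulo the invariance already known follows Ratner \cite{Rat} and Eskin and Mirzakhani \cite{EM}. The coupling used for (a) is a relative of Mineka's \cite{Min}, and it collects contributions of different steps at a common scale, as is done for Bernoulli convolutions in \cite{Var,BV}. The entropy found below the natural scale in (b) is the starting point of Hochman \cite{Hoc} and Hochman and Solomyak \cite{HS}, although their inverse theorems are not needed.

\section{Outline of the Paper}

Section~\ref{sec:main} leads to Theorem~\ref{thm:main}. It says that the coupling property is equivalent to a condition that looks far weaker: with probability bounded below, two copies of the walk can be made to miss each other narrowly. Part (d) of Theorem~\ref{thm:summary} and a description of stationary measures follow as corollaries.

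Section~\ref{sec:continuous} produces such near misses from a continuous component of $\mu$, which gives (a). Section~\ref{sec:finite} produces them from an excess of entropy, which gives (b). Section~\ref{sec:failure} proves (c). It closes with a dense free subgroup of $\SL_2(\R)$ that carries measures on both sides of the transition.

\section{The Main Theorem}\label{sec:main}

Some notation is needed first. Fix a Cartan involution $\theta$ and a compatible Iwasawa decomposition $G=KAN$, so that $P=MAN$ with $M$ the centralizer of $A$ in $K$. Let $\bar N$ be the unipotent group opposite to $N$. Lie algebras are denoted by German letters, and $\fg_\alpha$ is the space of the restricted root $\alpha$. Each $g$ can be written $g=k\exp(\kappa(g))\,l$ with $k,l\in K$ and $\kappa(g)$ in the closed positive chamber of $\fa$.

The inner product on $\fg$ is the one defined by the Killing form and $\theta$. Every finite-dimensional real representation $V$ is given an inner product for which $K$ is orthogonal and $A$ is symmetric, and $\|g\|_V$ is the operator norm. Then $\|g^{-1}\|=\|g\|$ and $\|g\|_V\leq\|g\|^C$ for some $C=C(V)$. Let $d$ be the \emph{right}-invariant Riemannian metric on $G$. Left multiplication by $g$ is $\|g\|$-Lipschitz for $d$. Put $o:=eP\in B$, let $m_B$ be the $K$-invariant probability measure on $B$, and let $J(g,\zeta)$ be the Jacobian of $g$ at $\zeta$ with respect to $m_B$.

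The steps are realized as the coordinates of $\Omega:=G^{\{1,2,\dots\}}$, with product measure $\P$ and shift $\sigma$. The following standard facts are due to Furstenberg, Guivarc'h and Raugi \cite{GR}, and Goldsheid and Margulis \cite{GM}. Proofs are in Chapters 4, 6 and 10 of \cite{BQ16}.

\begin{theorem}[Random Matrix Products]\label{thm:products}
Write $S_n=k_na_nl_n$ with $k_n,l_n\in K$ and $a_n=\exp\kappa(S_n)$.
\begin{enumerate}
\item[(i)] There is a measurable $\xi:\Omega\to B$, with law $\nu$, such that a.s.\ $\xi(\omega)=X_1\xi(\sigma\omega)$, $k_no\to\xi$, and $S_n\nu\to\delta_\xi$ weakly.
\item[(ii)] The sequence $\kappa(S_n)/n$ converges a.s.\ and in $L^1$ to some $\lambda\in\fa$ with $\alpha(\lambda)>0$ for all positive roots $\alpha$. Moreover,
\[
\Lambda(\mu)=\sum_{\alpha>0}\alpha(\lambda)\dim\fg_\alpha=-\iint\log J(g,\zeta)\,\mu(dg)\,\nu(d\zeta).
\]
\item[(iii)] Let $V$ be irreducible with highest restricted weight $\chi$, so that $\log\|g\|_V=\chi(\kappa(g))$. Then $n^{-1}\E\log|\psi\circ S_n|\to\chi(\lambda)$ uniformly over unit functionals $\psi\in V^*$. Such weights $\chi$ span $\fa^*$.
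\end{enumerate}
\end{theorem}

Since $\mu*\nu=\nu$ and $\mu$ is nondegenerate, $\nu$ has full support. The next definition describes other limits that the walk might have. The map $T$ accounts for a possible dependence on time.

\begin{definition}
A \emph{boundary} consists of a compact metric space $Z$ with a continuous $G$-action, a homeomorphism $T$ of $Z$ that commutes with $G$, and a measurable $z:\Omega\to Z$ such that a.s.\ $z(\omega)=X_1Tz(\sigma\omega)$. It is a \emph{flag boundary} if there is $z_0\in Z$, fixed by $P$ and $T$, such that a.s.\ $z(\omega)=gz_0$ for all $g$ with $go=\xi(\omega)$.
\end{definition}

For a normal subgroup $U$ of $P$ and $\zeta=go$, put $U_\zeta:=gUg^{-1}$. Limits in projective spaces are easy to understand.

\begin{lemma}\label{lem:line}
Let $V$ be a finite-dimensional real representation of $G$, and let $L$ be a measurable map from $\Omega$ to the lines in $V$ with $L(\omega)=X_1L(\sigma\omega)$ a.s. Then a.s.\ $P_{\xi(\omega)}$ preserves $L(\omega)$.
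\end{lemma}

\begin{proof}
Let $\eta$ be the law of $L$, so that $\mu*\eta=\eta$. Consider the subspaces of least dimension among those of positive $\eta$-mass. Any two of them meet in a null set, so their mass has a maximum, attained by finitely many. By stationarity, $\mu$-a.e.\ element permutes these finitely many subspaces. Hence $G$ permutes them and, being connected, preserves each. The event that $L$ lies in a given one of them is then shift-invariant, so it has probability one. After replacing $V$ with that subspace, all proper subspaces are $\eta$-null.

The measure $S_n\eta$ is the conditional law of $L$ given $n$ steps, so a.s.\ $S_n\eta\to\delta_{L(\omega)}$. Fix a typical $\omega$ and a subsequence along which $k_n\to k$, $l_n\to l$, and $a_n/\|a_n\|_V\to\Delta\neq0$. The map $\Delta$ is scalar on each weight space of $A$. Since $\alpha(\log a_n)\to\infty$ for every positive root $\alpha$, it vanishes on the space of weight $\chi$ whenever some $\chi+\alpha$ is a weight. Its image is therefore $P$-invariant. The kernel of $k\Delta l$ is $\eta$-null, so $k\Delta l$ maps $\eta$-a.e.\ line onto $L(\omega)$. These lines span $V$. Thus $L(\omega)=k\Delta(V)$, and $ko=\xi(\omega)$.
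\end{proof}

Let $\cU$ be the set of closed connected normal subgroups of $P$ that do not contain $N$. For $G=\SL_2(\R)$ its only member is the trivial group. For $U\in\cU$ and $\zeta\in B$, define a pseudometric on $G$ by
\[
D_\zeta(g,g'):=\inf_{u\in U_\zeta}d(gu,g')=d(g'g^{-1},U_{g\zeta}).
\]
The dependence on $U$ is left implicit. One has $D_\zeta\leq d$ and
\begin{equation}\label{eq:D}
D_\zeta(gx,g'x)=D_{x\zeta}(g,g'),\qquad D_\zeta(xg,xg')\leq\|x\|\,D_\zeta(g,g').
\end{equation}

\begin{definition}\label{def:miss}
The measure $\mu$ \emph{admits near misses modulo} $U\in\cU$ if there is $c>0$ with the following property. For each $\delta>0$ there is $\delta'>0$ such that, for each $n_0$, some measure on $\Omega\times\Omega$ of mass at least $c$, with both marginals at most $\P$, is carried by pairs $(\omega,\omega')$ that satisfy, for some $n\geq n_0$,
\begin{equation}\label{eq:miss}
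X_i=X_i'\ \text{ for } i\leq n_0\text{ and for }i>n,\qquad \delta'\leq D_{\xi(\sigma^n\omega)}(S_n,S_n')\leq\delta .
\end{equation}
Primes refer to $\omega'$.
\end{definition}

\begin{proposition}\label{prop:drift}
Suppose $\mu$ admits near misses modulo every $U\in\cU$. Then for every boundary, a.s.\ $N_{\xi(\omega)}$ fixes $z(\omega)$.
\end{proposition}

\begin{proof}
Let $G_\omega\subseteq P_{\xi(\omega)}$ be the stabilizer of the pair $(z(\omega),\xi(\omega))$. Then $G_\omega=X_1G_{\sigma\omega}X_1^{-1}$. The Lie algebra of $G_\omega$ depends measurably on $\omega$ and, by ergodicity, has constant dimension. Lemma~\ref{lem:line}, applied in an exterior power of $\fg$, shows that $P_{\xi(\omega)}$ normalizes it. The identity component of $G_\omega$ is therefore $U_{\xi(\omega)}$ for a closed connected normal subgroup $U$ of $P$. This subgroup is a shift-invariant function of $\omega$, so it is a.s.\ constant.

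Suppose for contradiction that $U\in\cU$, and take $c$ from Definition~\ref{def:miss}. The identity component of $G_\omega$ is open in $G_\omega$. Hence there is $\delta>0$ such that, with probability greater than $1-c/2$,
\begin{equation}\label{eq:discrete}
q\in G_\omega\ \text{ and }\ d(e,q)\leq\delta\quad\Longrightarrow\quad q\in U_{\xi(\omega)}.
\end{equation}
By Lusin's theorem there is a compact $\Omega_0\subseteq\Omega$ with $\P(\Omega_0)>1-c/2$ on which $z$ and $\xi$ are continuous, \eqref{eq:discrete} holds, $U_{\xi(\omega)}\subseteq G_\omega$, and
\[
z(\omega)=S_nT^nz(\sigma^n\omega),\qquad \xi(\omega)=S_n\xi(\sigma^n\omega),\qquad n\geq0 .
\]

Take $\delta'$ for this $\delta$. For each $n_0$, some pair $(\omega,\omega')\in\Omega_0\times\Omega_0$ satisfies \eqref{eq:miss}. The element $S_n'S_n^{-1}$ maps $(z(\omega),\xi(\omega))$ to $(z(\omega'),\xi(\omega'))$, and its distance from $U_{\xi(\omega)}$ lies in $[\delta',\delta]$. Multiplying it on the right by a suitable element of $U_{\xi(\omega)}$ gives $q$ with
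\[
qz(\omega)=z(\omega'),\qquad q\xi(\omega)=\xi(\omega'),\qquad d(e,q)\leq\delta,\qquad d(q,U_{\xi(\omega)})\geq\delta'.
\]
Let $n_0\to\infty$ along a subsequence for which $\omega$, $\omega'$ and $q$ converge. The sequences $\omega$ and $\omega'$ have the same limit, which lies in $\Omega_0$. All four relations pass to the limit, and there they contradict \eqref{eq:discrete}.
\end{proof}

Invariance under the rest of $P$, and under $T$, needs no further hypothesis.

\begin{proposition}\label{prop:rest}
A boundary for which a.s.\ $N_{\xi(\omega)}$ fixes $z(\omega)$ is a flag boundary.
\end{proposition}

\begin{proof}
Let $\eta$ be the law of $z$. For $\phi\in C(Z)$, the sequence $M_n:=\int\phi\,d(S_nT^n\eta)$ is a bounded martingale with limit $\phi(z(\omega))$, and $\sum_n\E(M_{n+j}-M_n)^2<\infty$ for every $j\geq1$. As in \cite{GR}, it follows that for $\P\otimes\mu^j$-a.e.\ $(\omega,w)$,
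\begin{equation}\label{eq:GR}
S_nT^n\eta\to\delta_{z(\omega)}\qquad\text{and}\qquad S_nwT^{n+j}\eta\to\delta_{z(\omega)}.
\end{equation}
Fix a typical $\omega$ and a subsequence along which $k_n\to k$ and $l_n\to l$. Put $y:=k^{-1}z(\omega)$. The set $\cO:=\bar NMAN$ is open and has full Haar measure, and the three factors of $g\in\cO$ in $\bar N$, $MA$ and $N$ depend continuously on $g$. Let $m(g)\in MA$ be the middle factor, and define $\Phi(g):=m(g)^{-1}y$. It is claimed that
\begin{equation}\label{eq:Phi}
\Phi(lwg)=T^j\Phi(lg)\qquad\text{whenever } w\in\supp\mu^j\text{ and } lg,\,lwg\in\cO .
\end{equation}

Fix $w$ satisfying \eqref{eq:GR}. Along a further subsequence, both $S_nT^nz(\omega')$ and $S_nwT^{n+j}z(\omega')$ tend to $z(\omega)$ for a.e.\ $\omega'$. Take such an $\omega'$ and $g$ with $go=\xi(\omega')$, and suppose $lg,lwg\in\cO$. The point $y':=g^{-1}z(\omega')$ is fixed by $N$. If $\bar u_n$ is the $\bar N$-factor of $l_ng$, then
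\[
S_nT^nz(\omega')=k_n\,(a_n\bar u_na_n^{-1})\,m(l_ng)\,a_nT^ny'.
\]
Since $a_n\bar u_na_n^{-1}\to e$, this gives $a_nT^ny'\to\Phi(lg)$. The same computation with $wg$ in place of $g$ gives $T^ja_nT^ny'\to\Phi(lwg)$. This proves the identity in \eqref{eq:Phi} for these $w$ and $g$. The claim follows by continuity, because $\nu$ has full support.

Taking $lg=\bar u\in\bar N$ in \eqref{eq:Phi} shows that $\Phi(lwl^{-1}\bar u)$, where defined, does not depend on $\bar u$. The elements $lwl^{-1}$ are dense in $G$, so $\Phi(g\bar u)=\Phi(g)$ whenever $g,g\bar u\in\cO$. Also $\Phi$ is right $N$-invariant. The elements that preserve $\Phi$ a.e.\ under right translation form a group containing $N$ and $\bar N$, and hence all of $G$. Thus $\Phi$ is constant, equal to $y$. So $MA$ fixes $y$, and by \eqref{eq:Phi} so does $T$. By hypothesis $N$ fixes $y$ too.

It follows that $y=g^{-1}z(\omega)$ for every $g$ with $go=\xi(\omega)$. This function of $\omega$ is shift-invariant, so it is a.s.\ equal to a constant $z_0$.
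\end{proof}

These propositions combine to give the criterion.

\begin{theorem}[Main Theorem]\label{thm:main}
The following are equivalent.
\begin{enumerate}
\item[(i)] $\mu$ has the coupling property.
\item[(ii)] $\TV{\beta*\mu^n}\to\TV{\beta*\nu}$ for every absolutely continuous finite signed measure $\beta$.
\item[(iii)] $\mu$ admits near misses modulo every $U\in\cU$.
\item[(iv)] Every boundary is a flag boundary.
\end{enumerate}
They imply the Poisson formula.
\end{theorem}

\begin{proof}
Put $\mathcal M f(g):=\int f(gx)\,\mu(dx)$. A \emph{harmonic sequence} is a sequence $\{f_n\}_{n\in\Z}$ in the unit ball of $L^\infty(G)$ with $f_n=\mathcal Mf_{n+1}$. For $\beta\in L^1(G)$ one has Derriennic's formula \cite{Der},
\begin{equation}\label{eq:dual}
\lim_n\TV{\beta*\mu^n}=\max\int f_0\,d\beta,
\end{equation}
where the maximum is over harmonic sequences. Indeed, $\int f_0\,d\beta=\int f_n\,d(\beta*\mu^n)$ gives one inequality. For the other, let $\phi_j$ be the sign of the density of $\beta*\mu^j$, and take a weak-$*$ limit point of $\{\mathcal M^{j-n}\phi_j\}_{n\leq j}$ as $j\to\infty$.

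\emph{(i) implies (ii) and the Poisson formula.} Let $\Pi F$ be the integral in \eqref{eq:poisson}. The operator $\Pi$ is the adjoint of the map $\beta\mapsto\beta*\nu$ from $L^1(G)$ to $L^1(B,m_B)$. If $X_0$ has a positive density, then $\Pi F(X_0S_n)\to F(X_0\xi)$ a.s.\ by martingale convergence, so $\Pi$ is an isometry. By the closed range theorem, its range is the annihilator of $\{\beta:\beta*\nu=0\}$. By (i) and \eqref{eq:dual}, the term $f_0$ of any harmonic sequence lies in this annihilator. Hence $f_0=\Pi F$ with $\|F\|_\infty\leq1$. For constant sequences this is the Poisson formula. In general it gives $\lim\TV{\beta*\mu^n}\leq\TV{\beta*\nu}$, and the reverse inequality holds because $\beta*\nu=\beta*\mu^n*\nu$.

\emph{(ii) implies (iii).} Given $U$ and $\delta$, choose $p\in N\setminus U$ with $d(e,p)\leq\delta/2$, and put $\delta':=d(p,U)/2$. Let $\beta$ be an absolutely continuous law carried by the ball of radius $\delta'/4$ about $e$. Put $q_j:=k_jpk_j^{-1}$, which fixes $k_jo$. The map $\zeta\mapsto\beta*\delta_\zeta$ is continuous in total variation, so Theorem~\ref{thm:products} (i) gives, a.s.\ as $j\to\infty$,
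\[
\TV{\beta*\delta_{q_jS_j}*\nu-\beta*\delta_{S_j}*\nu}\to0,\qquad d(q_j,U_{\xi(\omega)})\to2\delta'.
\]
Take $j\geq n_0$ large, and then $n$ large. Give $\omega$ and $\omega'$ the same first $j$ steps. By (ii), applied conditionally on these steps, the next $n-j$ steps can be coupled together with initial points $X_0,X_0'$ of law $\beta$ so that $X_0q_jS_n=X_0'S_n'$ with probability at least $3/4$. Let all later steps agree. On this event $d(S_n'S_n^{-1},q_j)\leq\delta'/2$. So with probability at least $1/2$, the distance from $S_n'S_n^{-1}$ to $U_{\xi(\omega)}$ lies in $[\delta',3\delta']\subseteq[\delta',\delta]$.

\emph{(iii) implies (iv).} Apply Propositions~\ref{prop:drift} and~\ref{prop:rest}.

\emph{(iv) implies (i).} Let $\{f_n\}$ be a harmonic sequence, and let $\phi$ be a smooth compactly supported probability density on $G$. The functions $f^\phi_n(g):=\int\phi(x)f_n(xg)\,dx$ satisfy $f^\phi_n=\mathcal Mf^\phi_{n+1}$ everywhere, and they share a Lipschitz constant for $d$. Let $Z$ be the space of $\Z$-indexed sequences of functions $G\to[-1,1]$ with that Lipschitz constant. It is compact under locally uniform convergence. Let $G$ act on $Z$ by right translation of the argument, and let $T$ shift the index. By martingale convergence,
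\[
z(\omega)_j(g):=\lim_nf^\phi_{n+j}(gS_n)
\]
defines a boundary. By (iv) there is a continuous $F$ on $B$ with $z(\omega)_0(g)=F(g\xi(\omega))$. Taking expectations gives $f_0^\phi=\Pi F$. If $\beta*\nu=\beta'*\nu$, it follows that $\int f_0^\phi\,d(\beta-\beta')=0$. Letting $\phi$ run through an approximate identity gives the same for $f_0$, and \eqref{eq:tv} follows from \eqref{eq:dual}.
\end{proof}

This contains Theorem~\ref{thm:summary} (d). The section ends with two further consequences.

\begin{corollary}\label{cor:symmetric}
Suppose $\mu$ has the coupling property. Then the walks induced on the symmetric space $K\backslash G$ from any two absolutely continuous initial laws admit a successful exact coupling.
\end{corollary}

\begin{proof}
Lift the initial laws to left $K$-invariant laws $\beta,\beta'$ on $G$. Then $\beta*\nu=m_B=\beta'*\nu$.
\end{proof}

\begin{corollary}\label{cor:stationary}
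Suppose $\mu$ has the coupling property, and let $G$ act continuously on a locally compact second countable space. Every probability measure $\eta$ on this space with $\mu*\eta=\eta$ has the form $\eta=\int_B g\eta_0\,d\nu(gP)$ for a $P$-invariant probability measure $\eta_0$.
\end{corollary}

\begin{proof}
Let $Z$ be the set of probability measures on the one-point compactification, and let $T$ be the identity. The martingale limit $z(\omega):=\lim S_n\eta$ defines a boundary and has mean $\eta$. Apply Theorem~\ref{thm:main} (iv).
\end{proof}

For example, every $P$-invariant probability measure on a stratum of unit-area translation surfaces is $\SL_2(\R)$-invariant \cite{EM}. The same is therefore true of every $\mu$-stationary probability measure when $\mu$ is as in Theorem~\ref{thm:summary} (a) or (b).

\section{The Case of a Continuous Component}\label{sec:continuous}

This section proves Theorem~\ref{thm:summary} (a). The two walks will differ in a single step. A small change in one step is magnified by the product of the steps before it, so each time offers a chance at one particular scale. The chances may tend to zero, but their sum over all scales diverges.

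\begin{lemma}\label{lem:pairs}
Suppose $\mu$ is not purely atomic. Then there are a compact $G_0\subseteq G$ and symmetric measures $\pi_j$ on $G_0\times G_0$, $j\geq1$, with marginals at most $\mu$, such that $\pi_j$ is carried by $\{(x,x'):e^{-j-1}\leq d(x,x')<e^{-j}\}$ and the masses $q_j$ of the $\pi_j$ satisfy $\sum_jq_j=\infty$.
\end{lemma}

\begin{proof}
Let $\mu_0\leq\mu$ be nonzero and atomless, with compact support $G_0$. Let $m_j(x)$ be the $\mu_0$-mass of the open ball of radius $e^{-j}$ about $x$, and set
\[
\tilde\pi_j(dx,dx'):=\frac{1_{\{e^{-j-1}\leq d(x,x')<e^{-j}\}}}{m_j(x)}\,\mu_0(dx)\,\mu_0(dx').
\]
Its first marginal is at most $\mu_0$. There is $C$, independent of $j$, such that each ball of radius $e^{-j}$ is covered by $C$ sets of diameter less than $e^{-j}$. The $\mu_0$-integral of $1/m_j$ over such a set is at most $1$. Hence the second marginal is at most $C\mu_0$.

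The mass of $\tilde\pi_j$ is $\int(1-m_{j+1}/m_j)\,d\mu_0$. For $x\in G_0$ the numbers $m_j(x)$ are positive and decrease to $0$, so $\sum_j(1-m_{j+1}(x)/m_j(x))=\infty$. To obtain $\pi_j$, add $\tilde\pi_j$ to its transpose and divide by $C+1$.
\end{proof}

Fix $U\in\cU$, and let $\fv$ be the orthogonal complement of $\fu$ in $\fg$. Both are $\Ad A$-invariant. Since $\fn\not\subseteq\fu$, there is a positive root $\alpha$ with $\fv\cap\fg_\alpha\neq0$. Define
\[
t(s):=\max\{\alpha(\kappa(s)):\alpha>0,\ \fv\cap\fg_\alpha\neq0\},\qquad s\in G.
\]
Thus $e^{t(s)}$ is the norm of $\Ad\exp\kappa(s)$ on $\fv$. The next lemma identifies it as the magnification factor.

\begin{lemma}\label{lem:size}
Let $G_0\subseteq G$ be compact. For every large enough $m$ there is $c_1>0$ with the following property. If $s\in G$, $x,x'\in G_0$, and $\rho:=e^{t(s)}d(x,x')\leq c_1$, then
\[
(\mu^m\otimes\nu)\{(w,\zeta):c_1\rho\leq D_\zeta(swx,swx')\leq\rho/c_1\}\geq c_1 .
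\]
\end{lemma}

\begin{proof}
Let $E_m$ be the linear span of $\Ad(\supp\mu^m)$. For $g\in\supp\mu$, both $\Ad(g)E_m$ and $E_m\Ad(g)$ lie in $E_{m+1}$, with equality once $\dim E_m$ has stabilized. For such $m$, the space $E_m$ is invariant under conjugation by $G$. Hence $\{g:\Ad(g)E_m=E_m\}$ is a closed normal subgroup, and $\supp\mu$ lies in one of its cosets. The quotient is Abelian, so the subgroup is $G$, and $E_m$ contains $\Ad G$. Since $\Ad$ is irreducible, compactness gives $c>0$ and finitely many $w_i\in\supp\mu^m$ with
\begin{equation}\label{eq:direction}
\max_i|\langle\Ad(w_i)Y,Y'\rangle|\geq c\,|Y|\,|Y'|,\qquad Y,Y'\in\fg .
\end{equation}

Below, $\rho$ is small, and implied constants do not depend on $s,x,x'$. Write $s=kal$ with $k,l\in K$ and $a=\exp\kappa(s)$, and write $x'x^{-1}=\exp Y$ with $|Y|\asymp d(x,x')$. Choose a unit vector $Y_0\in\fv$ with $\Ad(a)Y_0=e^{t(s)}Y_0$. By \eqref{eq:direction}, choose $i$ with $|\langle\Ad(lw_i)Y,Y_0\rangle|\geq c|Y|$.

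Let $r>0$ be a small constant. Consider the pairs $(w,\zeta)$ with $w$ within $r$ of $w_i$ and $x\zeta$ within $r$ of $(lw_i)^{-1}o$, for a fixed Riemannian metric on $B$. Their $\mu^m\otimes\nu$-mass is bounded below, since $\nu$ has full support. For such a pair, $lwx\zeta=\bar uo$ with $\bar u\in\bar N$ and $d(e,\bar u)=O(r)$. The element $g:=\bar u^{-1}lw$ is within $O(r)$ of $lw_i$, and $gx\zeta=o$. By the inverse function theorem,
\[
g\exp(Y)g^{-1}=\exp(Y_1)\,u,\qquad Y_1\in\fv,\ u\in U,
\]
where $Y_1$ is the orthogonal projection of $\Ad(g)Y$ to $\fv$, up to $O(|Y|^2)$. For small $r$ and $\rho$, it follows that $|Y_1|=O(|Y|)$ and $|\langle Y_1,Y_0\rangle|\geq c|Y|/2$. Therefore $Y_2:=\Ad(a)Y_1\in\fv$ satisfies $|Y_2|\asymp\rho$.

The element $k':=ka\bar ua^{-1}$ lies in a fixed compact set, because $\Ad a$ does not expand $\bar\fn$. One has
\[
swx=k'\cdot agx,\qquad swx'=k'\exp(Y_2)(aua^{-1})\cdot agx,\qquad agx\zeta=o .
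\]
By \eqref{eq:D}, and since $U$ is closed and $Y_2\perp\fu$,
\[
D_\zeta(swx,swx')=D_o(k',k'\exp Y_2)\asymp d(\exp Y_2,U)\asymp|Y_2|\asymp\rho .\qedhere
\]
\end{proof}

The first moment ensures that the walk does not jump over the useful scales.

\begin{lemma}\label{lem:renewal}
For every large enough $m$, with $R_n:=S_{(m+1)n}$, there is an integer $L\geq1$ such that
\[
\P\big(t(R_n)\in[v,v+L]\text{ for some }n\big)\geq\tfrac12,\qquad v>0 .
\]
\end{lemma}

\begin{proof}
For $V$ irreducible and $s\in G$, there is a unit functional $\psi$ such that
\[
\|s\|_V|\psi\circ g|\leq\|sg\|_V\leq\|s\|_V\|g\|_V,\qquad g\in G.
\]
By Theorem~\ref{thm:products}, it follows that $|t(sg)-t(s)|\leq C\log\|g\|$, and that $\E\kappa(sS_n)-\kappa(s)=n\lambda+o(n)$ uniformly in $s$. Applying the root that attains $t(s)$ shows that, for large $m$, one has $\E\,t(sS_{m+1})\geq t(s)+1$ for all $s$.

Put $t_n:=t(R_n)$. Then $|t_{n+1}-t_n|\leq I_{n+1}$, where the $I_{n+1}:=C\log\|R_n^{-1}R_{n+1}\|$ are i.i.d.\ and integrable. So there is a constant $C'$ such that $\min(t_{n+1}-t_n,C')$ has conditional mean at least $1/2$ given the past. Let $\tau$ be the first $n$ with $t_n\geq v$. Apply optional stopping to the truncated increments, starting from the first time that $t_n\geq v-i$. This shows that $\tau<\infty$ a.s.\ and that
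\[
\E\,\#\{n<\tau:v-t_n\leq i\}\leq2(i+C'),\qquad i\geq0 .
\]
Since $I_{n+1}$ is independent of the past,
\[
\P(t_\tau>v+L)\leq\sum_n\P(n<\tau,\ I_{n+1}>L,\ v-t_n\leq I_{n+1})\leq2\,\E\big[(I_1+C')1_{\{I_1>L\}}\big].
\]
This is at most $1/2$ for large $L$.
\end{proof}

\begin{theorem}\label{thm:continuous}
If $\mu$ is not purely atomic, then it has the coupling property.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:main}, it suffices to produce near misses modulo the fixed group $U$. Take $G_0,\pi_j,q_j,m,c_1$ and $L$ from the three lemmas. Given $\delta$, choose an integer $b\geq1$ with $e^{-b}\leq c_1\min(1,\delta)$, and put $\delta':=c_1e^{-b-L-1}$. For $s\in G$, let $j(s)$ be the least integer that maximizes $q_j$ over $j\in[t(s)+b,t(s)+b+L]$.

Construct $\omega$ and $\omega'$ in blocks of $m+1$ steps, the first $n_0$ blocks being identical. Suppose the first $n\geq n_0$ blocks are identical, with product $R_n$. Give the next two blocks the same first $m$ steps. Independently of these, choose their last steps $(x,x')$ according to the sum of $\pi_{j(R_n)}$ and the measure on the diagonal that makes both marginals equal to $\mu$. If $x\neq x'$, say that the walks \emph{split}, and let all later steps be identical. Both $\omega$ and $\omega'$ have law $\P$.

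Let $A_j$ be the event that $j\in[t(R_n)+b,t(R_n)+b+L]$ for some $n$, where $R_n$ is computed from $\omega$. Then
\[
\sum_jq_j1_{A_j}\leq(L+1)\sum_nq_{j(R_n)},
\]
and $\P(A_j)\geq1/2$ for large $j$ by Lemma~\ref{lem:renewal}. The left side has infinite integral over any event of probability greater than $1/2$. It is therefore infinite with probability at least $1/2$. By the conditional Borel--Cantelli lemma, the right side is a.s.\ finite on the event that the walks never split. Hence they split with probability at least $1/2$.

Condition on a split in block $n+1$ and on the values of $R_n,x,x'$. Then
\[
e^{-b-L-1}\leq e^{t(R_n)}d(x,x')\leq e^{-b}.
\]
Let $w$ be the product of the first $m$ steps of that block, and let $\zeta$ be the limit flag of the steps after the block. The conditional law of $(w,\zeta)$ is $\mu^m\otimes\nu$. By Lemma~\ref{lem:size}, $D_\zeta(R_nwx,R_nwx')\in[\delta',\delta]$ with conditional probability at least $c_1$. Thus Definition~\ref{def:miss} holds with $c=c_1/2$.
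\end{proof}

\section{The Finitely Supported Case}\label{sec:finite}

In this section $\mu$ has finite support. Call $\mu$ \emph{exponentially separated} if there is $C$ such that, for infinitely many $n$,
\begin{equation}\label{eq:sep}
d(W,W')\geq e^{-Cn}\qquad\text{for all distinct }W,W'\in\supp\mu^n .
\end{equation}
This holds under the algebraicity assumption of Theorem~\ref{thm:summary} (b). Indeed, a nonzero entry of $\Ad W-\Ad W'$ lies in a fixed number field, and its denominator and conjugates are at most $e^{O(n)}$, so its modulus is at least $e^{-O(n)}$. If $\Ad W=\Ad W'$, then $W'W^{-1}$ lies in the finite center.

Two close products might remain close modulo $U$ after being magnified. The next lemma excludes this, at the price of inserting one of finitely many words on each side. Put $\gamma(s):=\max_{\alpha>0}e^{-\alpha(\kappa(s))}$.

\begin{lemma}\label{lem:separation}
Let $U\in\cU$. There are a finite set $\cS\subseteq\bigcup_{j\geq1}\supp\mu^j$ and constants $c_2,C_2>0$ with the following property. Let $s,W,W'\in G$ and $\zeta\in B$. If $d(W,W')\leq c_2$ and $D_\zeta(sgWg',sgW'g')\leq1$ for all $g,g'\in\cS$, then
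\[
d(W,W')\leq C_2\|W\|^{C_2}\gamma(s).
\]
\end{lemma}

\begin{proof}
Let $V:=\bigwedge^{\dim\fn}\fg$, let $v_1$ be a unit vector in $\bigwedge^{\dim\fn}\fn$, and put $\psi:=\langle\cdot,v_1\rangle$. The group $P$ acts on $v_1$ by a character $\chi$, and $\fn v_1=0$. The weight of $v_1$ is the sum of the positive roots with multiplicity. Its weight space is $\R v_1$, and every other weight is smaller by a nonempty sum of positive roots. Hence
\begin{equation}\label{eq:wedge}
\|s\|_{\wedge^2V}\leq\gamma(s)\|s\|_V^2 .
\end{equation}

Choose a positive root $\alpha$ and a nonzero $Y_0\in\fg_\alpha$ orthogonal to $\fu$. Put $Y_-:=\theta Y_0$ and $v_2:=Y_-v_1$. Then $\psi(v_2)=0$. Also $\psi(Y_0v_2)=\psi([Y_0,Y_-]v_1)\neq0$, because $[Y_0,Y_-]$ is a nonzero multiple of the coroot of $\alpha$.

The annihilator $\fu'$ of $\fu$ under the Killing form contains $Y_-$ and $\fn$. Since $[\fu,\fp]\subseteq\fu$, the space $[\fu,\fu']$ lies in the annihilator of $\fp$, which is $\fn$. As $U$ is connected, $\Ad(u)Y_-\in Y_-+\fn$ for $u\in U$. Therefore
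\begin{equation}\label{eq:scalar}
uv_1=\chi(u)v_1,\qquad uv_2=\chi(u)v_2,\qquad u\in U .
\end{equation}

Define functions on $G\times G$ by
\[
F_{W,W'}(g,g'):=\psi(gWg'v_1)\,\psi(gW'g'v_2)-\psi(gWg'v_2)\,\psi(gW'g'v_1).
\]
They lie in the finite-dimensional space $\mathcal E$ spanned by the products of a matrix coefficient of $V\otimes V$ at $g$ and another at $g'$. This space is invariant under left and right translations in each variable. Fix a norm on it. In the rest of the proof, $C$ denotes constants that do not depend on $s,W,W',\zeta$.

The smooth map $x\mapsto F_{e,x}$ vanishes at $e$, and $F_{e,x}(g,g^{-1})=\psi(gxg^{-1}v_2)$. If its differential at $e$ kills $Y$, then $\psi((\Ad(g)Y)v_2)=0$ for all $g$, so $Y=0$ by irreducibility of $\Ad$. Thus $d(e,x)\leq C\|F_{e,x}\|$ when $d(e,x)\leq c_2$, for a small $c_2$. Now $F_{W,xW}(g,g')=F_{e,x}(g,Wg')$, so taking $x=W'W^{-1}$ gives
\begin{equation}\label{eq:lower}
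d(W,W')\leq C\|W\|^C\|F_{W,W'}\| .
\end{equation}

By nondegeneracy, $\cS$ can be chosen so that no nonzero element of $\mathcal E$ vanishes on $\cS\times\cS$. Since $K$ is compact,
\begin{equation}\label{eq:test}
\|F\|\leq C\max_{g,g'\in\cS}|F(lg,g'k')|,\qquad F\in\mathcal E,\quad l,k'\in K .
\end{equation}
Write $s=k\exp(\kappa(s))\,l$ and $\zeta=k'o$ with $k,l,k'\in K$. Fix $g,g'\in\cS$, and put $y:=sgWg'k'$ and $y':=sgW'g'k'$. By hypothesis, $y'=qyu$ with $d(e,q)\leq1$ and $u\in U$. Exchanging $W$ and $W'$ changes the sign of $F_{W,W'}$ and changes $\|W\|$ by a bounded factor, so one may assume $|\chi(u)|\leq1$. The unit functional $\phi:=\psi\circ k^{-1}$ satisfies $\phi\circ s=\|s\|_V\,\psi\circ l$. By \eqref{eq:scalar},
\[
\|s\|_V^2\,F_{W,W'}(lg,g'k')=\chi(u)\,\phi(qv),\qquad\text{where } v:=\phi(yv_1)\,yv_2-\phi(yv_2)\,yv_1 .
\]
Here $|v|\leq|yv_1\wedge yv_2|\leq C\|W\|^C\|s\|_{\wedge^2V}$. So \eqref{eq:wedge} gives $|F_{W,W'}(lg,g'k')|\leq C\|W\|^C\gamma(s)$. Combining this with \eqref{eq:test} and \eqref{eq:lower} completes the proof.
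\end{proof}

The following is slightly more general than Theorem~\ref{thm:summary} (b).

\begin{theorem}\label{thm:finite}
If $\mu$ is finitely supported and exponentially separated, and $h(\mu)>\Lambda(\mu)$, then $\mu$ has the coupling property.
\end{theorem}

\begin{proof}
Fix $U\in\cU$. Again it suffices to produce near misses modulo $U$. Put $b:=\max_{g\in\supp\mu}\|g\|$ and $\epsilon:=(h(\mu)-\Lambda(\mu))/2$, and take $\cS$ from Lemma~\ref{lem:separation}. Let $\delta\leq1$ and $n_0$ be given. An integer $L\geq1$ will be chosen below, independently of $\delta$ and $n_0$. Put $\delta':=\delta b^{-L}/2$. Finally, let $n$ be a large integer for which \eqref{eq:sep} holds.

\emph{Partitions.} Given a pseudometric on $\supp\mu^n$ and $r>0$, form an \emph{$r$-partition} as follows. Choose a maximal set of centers at mutual distances at least $r$, and assign each point to a center at distance less than $r$. These choices are made greedily in a fixed order, so they are measurable. All entropies of partitions refer to $\mu^n$.

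Let $\cP_0$ be an $r_0$-partition for $d$, where $r_0>0$ is small and does not depend on $n$. For each $\epsilon'>0$, the set $\{g:|\kappa(g)-n\lambda|\leq\epsilon'n\}$ has $\mu^n$-mass tending to one. By the integration formula in Cartan coordinates, its $1$-neighborhood has Haar measure at most $e^{\Lambda(\mu)n+O(\epsilon'n)}$ for large $n$. Balls of radius $r_0/2$ about the centers are disjoint and have equal Haar measure. Since also $|\supp\mu^n|\leq e^{O(n)}$, it follows that $H(\cP_0)\leq\Lambda(\mu)n+o(n)$. Hence, for large $n$,
\begin{equation}\label{eq:hidden}
H(\mu^n)-H(\cP_0)\geq\epsilon n .
\end{equation}

Let $x_1,x_2,\dots$ be independent with law $\mu$, and put $s_j:=x_j\dotsm x_1$. Let $\omega''$ have law $\P$, independently, and put $\zeta:=\xi(\omega'')$. These variables are called the \emph{environment}. For $g,g'\in\cS$ and $i\geq0$, define
\[
D_i^{g,g'}(W,W'):=D_\zeta(s_{n_0+iL}\,gWg',\ s_{n_0+iL}\,gW'g').
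\]
For $i\geq1$, let $\cP_i^{g,g'}$ be a $\delta'$-partition for $D_i^{g,g'}$, and put $\cP_0^{g,g'}:=\cP_0$. Take $r_0$ so small that the cells of $\cP_0$ have $d$-diameter at most $c_2$ and $D_0^{g,g'}$-diameter at most $2\delta'$. By \eqref{eq:D}, $D_{i+1}^{g,g'}\leq b^LD_i^{g,g'}$. So for every $i\geq0$,
\begin{equation}\label{eq:diam}
\text{the cells of $\cP_i^{g,g'}$ have $D_{i+1}^{g,g'}$-diameter at most $\delta$.}
\end{equation}
Each ball in $G/U_\zeta$ is the image of a $d$-ball of the same radius, and $d$-balls of a given radius are all isometric. Thus there is $C_0\geq1$, depending only on $G$, such that for $i\geq1$ and $\delta'\leq R\leq1$,
\begin{equation}\label{eq:count}
\text{a $D_i^{g,g'}$-ball of radius $R$ meets at most $C_0(R/\delta')^{\dim G}$ cells of $\cP_i^{g,g'}$.}
\end{equation}

\emph{Choice of a scale.} By Theorem~\ref{thm:products} (ii), there is $c_3>0$ such that $\gamma(s_j)\leq e^{-c_3j}$ with probability tending to one. Also $\|W\|\leq b^n$ on $\supp\mu^n$. Lemma~\ref{lem:separation} and \eqref{eq:sep} therefore give a constant $C_1$, independent of $L$, $\delta$ and $n_0$, with the following property. If $I:=\lceil C_1n/L\rceil$ and $n$ is large, then with probability at least $1/2$, the partitions $\cP_0$ and $\cP_I^{g,g'}$, $g,g'\in\cS$, together separate the points of $\supp\mu^n$. On that event, \eqref{eq:hidden} gives
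\[
\epsilon n\leq\sum_{g,g'}H(\cP_I^{g,g'}\mid\cP_0)\leq\sum_{g,g'}\sum_{i<I}H(\cP_{i+1}^{g,g'}\mid\cP_i^{g,g'}).
\]
For large $n$ one has $I\leq2C_1n/L$. Averaging over the environment yields nonrandom $g,g'$ and $i$ such that
\begin{equation}\label{eq:gain}
\E\,H(\cP_{i+1}^{g,g'}\mid\cP_i^{g,g'})\geq c_4L,\qquad\text{where } c_4:=\frac{\epsilon}{4|\cS|^2C_1}.
\end{equation}
Fix them, and drop the superscripts.

\emph{The coupling.} Given the environment, sample $W$ from $\mu^n$. Then sample $W'$ from $\mu^n$ conditioned on the $\cP_i$-cell of $W$. Each of $W$ and $W'$ has law $\mu^n$ and is independent of the environment. By \eqref{eq:diam}, $D_{i+1}(W,W')\leq\delta$. Let $p$ be the probability that $D_{i+1}(W,W')\geq\delta'$.

The left side of \eqref{eq:gain} is the conditional entropy of the $\cP_{i+1}$-cell of $W$, given $W'$ and the environment. To bound it, first reveal whether $D_{i+1}(W,W')\geq\delta'$, and then use \eqref{eq:count} with $R=\delta$ or $R=\delta'$ accordingly. This gives
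\[
c_4L\leq\log(2C_0)+p\,L\log(2b)\dim G .
\]
Choose $L$ with $c_4L\geq2\log(2C_0)$. Then $p\geq c_4/(2\log(2b)\dim G)$.

For each element of $\cS$, fix a word in $\supp\mu$ with that product. Form $\omega$ by concatenating the following, in order: the steps $x_{n_0+(i+1)L},\dots,x_1$; the word for $g$; a sequence of $n$ independent $\mu$-steps conditioned to have product $W$; the word for $g'$; and $\omega''$. Form $\omega'$ in the same way from $W'$. Each has the law $\P$ conditioned on two fixed words occurring at fixed places. That event has probability at least a constant $c_5>0$ depending only on $\mu$ and the words chosen for $\cS$. So $c_5$ times the law of $(\omega,\omega')$ has marginals at most $\P$, and it gives mass at least $c_5p$ to pairs satisfying \eqref{eq:miss}. The lower bound on $c_5p$ does not depend on $\delta$ or $n_0$, as required.
\end{proof}

\section{Failure of Exact Coupling}\label{sec:failure}

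It remains to prove Theorem~\ref{thm:summary} (c), which shows that the threshold in Theorem~\ref{thm:finite} is the right one. By Theorem~\ref{thm:main}, the coupling property fails whenever the Poisson formula does. The following is therefore enough.

\begin{theorem}\label{thm:failure}
If $\mu$ is finitely supported and the Poisson formula holds, then $h(\mu)\geq\Lambda(\mu)$.
\end{theorem}

\begin{proof}
Replacing $\mu$ with $(\delta_e+\mu)/2$ halves both $h$ and $\Lambda$, and it changes neither $\nu$ nor the harmonic functions. So assume $\TV{\mu^{n+1}-\mu^n}\to0$. Then every harmonic sequence is constant in $n$.

Let $X_0$ have density $p_0(g):=c\|g\|^{-b}$, where $b$ is large enough for integrability and $c$ is the normalizing constant. Let $p_n$ be the density of $Y_n:=X_0S_n$, and put $Y_\infty:=X_0\xi$. Since $p_0$ is left $K$-invariant, $Y_\infty$ has law $m_B$. From $p_n(y)=\sum_s\mu^n(s)\,p_0(ys^{-1})$ one finds that, for a constant $C$,
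\begin{equation}\label{eq:harnack}
\left|\log\frac{p_n(gy)}{p_n(y)}\right|\leq b\log\|g\|,\qquad\left|\log\frac{p_{n+1}(y)}{p_n(y)}\right|\leq C,\qquad p_n(y)\geq c\,\mu^n(y).
\end{equation}

The tail $\sigma$-algebra of $\{Y_n\}$ is generated by $Y_\infty$, up to null sets. Indeed, the conditional probabilities of a tail event given $Y_n$ form a harmonic sequence. By the Poisson formula they equal $\Pi F(Y_n)$ for some $F$, and so they converge to $F(Y_\infty)$.

Fix $g\in G$ and $i\in\{0,1\}$. The function $p_{n+i}(g\,\cdot)$ is the density at time $n$ of the walk with initial density $p_i(g\,\cdot)$. The limit flag of that walk has law $g^{-1}m_B=J(g,\cdot)\,m_B$. By reverse martingale convergence, a.s.
\[
\frac{p_{n+i}(gY_n)}{p_n(Y_n)}=\E\left[\frac{p_i(gX_0)}{p_0(X_0)}\,\middle|\,Y_n,Y_{n+1},\dots\right]\longrightarrow\E\left[\frac{p_i(gX_0)}{p_0(X_0)}\,\middle|\,Y_\infty\right]=J(g,Y_\infty).
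\]
By the equicontinuity in \eqref{eq:harnack}, a.s.\ this holds for all $g$ at once. Apply it to $gX_0^{-1}$ with $i=1$ and to $X_0^{-1}$ with $i=0$. The chain rule for $J$ gives
\[
\frac{p_{n+1}(gS_n)}{p_n(S_n)}\longrightarrow\frac{J(gX_0^{-1},X_0\xi)}{J(X_0^{-1},X_0\xi)}=J(g,\xi).
\]
For $g\in\supp\mu$, the logarithm of the left side is bounded, by \eqref{eq:harnack}. Hence $u_n:=-\E\log p_n(S_n)$ satisfies
\[
u_{n+1}-u_n\longrightarrow-\iint\log J(g,\zeta)\,\mu(dg)\,\nu(d\zeta)=\Lambda(\mu).
\]
The last inequality in \eqref{eq:harnack} gives $u_n\leq H(\mu^n)-\log c$. Dividing by $n$ completes the proof.
\end{proof}

Lastly, both sides of the transition are shown to occur on the same subgroup. The second half of the example raises the exponent while keeping the entropy bounded, a device of Kaimanovich and Le Prince \cite{KL}.

\begin{example}
Let $G:=\SL_2(\R)$ and $t:=\sqrt2-1$, and put
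\[
a:=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad b:=\begin{pmatrix}1&0\\t&1\end{pmatrix}.
\]
The Galois conjugate of $t$ has modulus greater than $2$, so $a$ and $b$ freely generate a free group by ping-pong. This group is Zariski dense. By Shimizu's lemma it is not discrete, because $t^2<1$. It is therefore dense in $G$.

Let $\mu$ be uniform on $\{a^{\pm1},b^{\pm1}\}$. Then
\[
h(\mu)=\tfrac12\log3>0.54,\qquad\Lambda(\mu)\leq2\log\|a\|_{\R^2}=2\operatorname{arsinh}(t/2)<0.42 .
\]
By Theorem~\ref{thm:finite}, this measure with four atoms has the coupling property and satisfies the Poisson formula.

Next, the element $g:=ab$ has an eigenvalue $\vartheta>1$, and $a$ does not fix its contracted line. For $R\geq1$, let $\mu_R$ be uniform on $\{a^{\pm1},b^{\pm1},g^R,g^Ra^{\pm1}\}$. For any unit vector $v\in\R^2$, at least two of $v,av,a^{-1}v$ make an angle with the contracted line that is bounded below. Hence
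\[
\int\log|xv|\,\mu_R(dx)\geq\tfrac17R\log\vartheta-C,
\]
with $C$ independent of $v$ and $R$. It follows that $\Lambda(\mu_R)\to\infty$, whereas $h(\mu_R)\leq\log7$. By Theorem~\ref{thm:failure}, for large $R$ there is a bounded $\mu_R$-harmonic function on $G$ that is not a Poisson integral. There are then two absolutely continuous initial laws that give the same law to the limit flag and yet admit no successful exact coupling.
\end{example}

\end{document}
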